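# The stochastic heat equation with distributional drift is strongly well posed for every exponent above −2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional heat equation with additive space-time white noise and a drift in the Hölder–Besov space $C^\alpha$. Strong well-posedness was known for $\alpha>-1$, and weak well-posedness on compact domains for $\alpha>-3/2$. We prove strong existence, pathwise uniqueness and continuous dependence on the drift for every $\alpha>-2$, on the circle, on an interval and on the line. We also show that continuous dependence fails at $\alpha=-2$.

## 1. Introduction

Consider
$$\partial_tu=\tfrac12\partial_x^2u+b(u)+\dot W,\qquad t\in[0,1],\ x\in D. \tag{1}$$
Here $W$ is a space-time white noise for a filtration $(\mathcal F_t)$, and $u_0$ is a bounded measurable function. The domain $D$ is $\mathbb R$, the circle $\mathbb T=\mathbb R/\mathbb Z$, or $[0,1]$ with Neumann conditions.

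### Previous results

Gyöngy and Pardoux [10] proved strong well-posedness for bounded or suitably integrable $b$. Bounebache and Zambotti [5] constructed weak solutions for measure-valued $b$. For general distributions, the best results we know are these.

- Athreya, Butkovsky, Lê and Mytnik [2] proved strong existence and uniqueness for $b\in B^\alpha_{q,\infty}$ with $\alpha>-1$ and $\alpha-1/q\ge-1$. They proved weak existence for $\alpha-1/q>-3/2$.
- Butkovsky and Mytnik [6] proved uniqueness in law for $b\in C^\alpha=B^\alpha_{\infty,\infty}$ with $\alpha>-3/2$, on the two compact domains.
- Dareiotis, Holland and Lê [7] reached $\alpha>-1$ for multiplicative noise.

These results leave strong existence and pathwise uniqueness open for general $b\in C^\alpha$ with $\alpha\le-1$. They leave even existence open for $\alpha\le-3/2$. For additive SDEs, uniqueness in law can hold while pathwise uniqueness fails [11].

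### New results

Let $P_t$ be the semigroup of $\frac12\partial_x^2$ on $D$, with kernel $P_t(x,y)$. Let $G_\varepsilon$ be Gaussian convolution of variance $\varepsilon$ on $\mathbb R$. "Smooth" means bounded with bounded derivatives of all orders. For $\beta<0$ we norm $C^\beta$ by
$$|f|_\beta=\sup_{0<\varepsilon\le1}\varepsilon^{-\beta/2}\|G_\varepsilon f\|_\infty .$$
Let $\mathcal B^\beta$ be the closure of the smooth functions in $C^\beta$. It contains $C^\alpha$ for every $\alpha>\beta$, and $G_\varepsilon b\to b$ in norm for each $b\in\mathcal B^\beta$. Throughout, we fix
$$\beta=-2+4\kappa,\qquad 0<\kappa<\tfrac14 .$$

For a random field $\phi$ on $D$ put $\|\phi\|_p=\sup_x\|\phi(x)\|_{L^p(\Omega)}$. All fields are jointly measurable, with these norms finite. For smooth $f$ and $\mathcal F_s$-measurable $\phi$ define
$$V_{s,t}(x)=\int_s^t\!\!\int_DP_{t-r}(x,y)W(dr,dy),\qquad X_{s,t}\phi=P_{t-s}\phi+V_{s,t},$$
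$$J^f_{s,t}[u]=\int_s^tP_{t-r}f(u_r)\,dr,\qquad I^f_{s,t}(\phi)=J^f_{s,t}[X_{s,\cdot}\phi].$$
By (9) below, $I^f$ extends continuously to $f\in\mathcal B^\beta$. For an adapted process $u$ we write
$$\psi_{s,t}=u_t-X_{s,t}u_s,\qquad e_{s,t}=\psi_{s,t}-I^b_{s,t}(u_s).$$

**Definition.** Let $b\in\mathcal B^\beta$. A *solution* of (1) is an adapted process $u$, with $\psi_{0,t}(x)$ continuous in $(t,x)$, such that:

- **(a)** for each $(t,x)$, $J^{G_\varepsilon b}_{0,t}[u](x)\to\psi_{0,t}(x)$ in probability as $\varepsilon\to0$;
- **(b)** for each $p\ge2$ there is $K_p$ with $\|e_{s,t}\|_p\le K_p(t-s)^{3/4}t^{-1/4}$ for $0\le s<t\le1$.

This follows Bass and Chen [4] and [1, 2]: the drift is a limit of mollified drifts and obeys a regularity condition. Condition (b) is modelled on controlled paths [9]. For smooth $b$, the classical mild solution satisfies the definition.

**Theorem A.** *Let $b\in\mathcal B^\beta$. Then (1) has a solution adapted to the filtration of $W$. Any two solutions with the same $W$ and $u_0$ are indistinguishable. If $b_n\to b$ in $\mathcal B^\beta$ and $u_0^n\to u_0$ uniformly, then the solutions satisfy $\sup_t\|u^n_t-u_t\|_p\to0$ for all $p<\infty$.*

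Since $\kappa$ is arbitrary, this covers every $b\in C^\alpha$ with $\alpha>-2$. Examples are the finite parts of $|u|^{-\gamma}$ for $1<\gamma<2$, and the derivative of a fixed sample of periodic white noise.

Above $-3/2$ the theorem settles the problem in the formulation of [2, 6]. There the convergence in (a) must be locally uniform, along every smooth sequence that is bounded in $C^\alpha$ and converges to $b$ in all $C^{\alpha'}$ with $\alpha'<\alpha$. Condition (b) is replaced by membership in the class $\mathcal V(5/8)$: for all $p$, $\sup_t\|u_t\|_p<\infty$ and $\|\psi_{s,t}\|_p\le C_p(t-s)^{5/8}$.

**Corollary B.** *For $b\in C^\alpha$ with $\alpha>-3/2$, strong existence and pathwise uniqueness hold in the class $\mathcal V(5/8)$ of [2, 6], on all three domains.*

The exponent in Theorem A cannot be lowered, because its stability assertion fails at $-2$.

**Theorem C.** *Let $D=\mathbb T$. There are trigonometric polynomials $b_n$ with $|b_n|_{-2}\to0$, and $u_0\in C(\mathbb T)$, such that the solutions $u^n_1$ do not converge in law to the solution with zero drift.*

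We make no claim about pathwise uniqueness for individual drifts of regularity $-2$ or lower.

### Method

We start from the strategy of Athreya, Butkovsky and Mytnik [1] for stable SDEs. There a Zvonkin corrector trades the distributional drift for a martingale with a more regular coefficient. The drift has time regularity above $1/2$ and is handled by dyadic Riemann sums in $L^p(\Omega)$. A one-dimensional argument then gives uniqueness.

We use a finite-time corrector on every dyadic interval, as in Lê's stochastic sewing [13], together with three further observations.

1. If the martingale is kept as a *space-time* stochastic integral, its coefficient is Lipschitz in $u$ for all $\beta>-2$ (Lemma 2).
2. Power counting suggests that the second-order term diverges for $\beta\le-3/2$. But its two factors come from the same scalar distribution, so the leading singularity cancels by symmetry (Lemma 3).
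3. No Gronwall inequality is needed. Over a step of length $H$, two solutions with the same starting point and sufficiently close drifts differ by $o(H)$. A small upward push absorbs this error, and the comparison principle propagates the resulting order. The push barely changes the law.

The last step combines the "monotonicity and consistency" principle of Barles and Souganidis [3] with the removal of a small control by a change of measure, as in [6, 12].

## 2. The first corrector

From now on $p\ge2$ and all drifts have $|\cdot|_\beta\le M_0$. Unless stated otherwise, constants in $\lesssim$ depend only on $\kappa,p,M_0$. We write $E_s=E[\,\cdot\,|\mathcal F_s]$, let $|x-y|$ be the distance in $D$, and put
$$\operatorname{Lip}_p(\phi)=\sup_{x\ne y}\frac{\|\phi(x)-\phi(y)\|_{L^p}}{|x-y|},\qquad \rho_t(x)=\operatorname{Var}V_{0,t}(x)=\int_0^tP_{2r}(x,x)\,dr .$$
The following standard bounds hold for bounded times. They follow from the Gaussian kernel by the method of images.
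$$\int P_t(x,y)|x-y|^kdy\lesssim_k t^{k/2},\quad \operatorname{Lip}_p(P_t\phi)\lesssim t^{-1/2}\|\phi\|_p,\quad \operatorname{Lip}_p(P_tV_{0,s})\lesssim t^{-1/4}, \tag{2}$$
$$\rho_t(x)\asymp t^{1/2},\qquad |\rho_t(x)-\rho_r(y)|+E|V_{0,t}(x)-V_{0,r}(y)|^2\lesssim|t-r|^{1/2}+|x-y| . \tag{3}$$

Call a family $Z_{s,t}$ *additive* if $Z_{s,t}=P_{t-a}Z_{s,a}+Z_{a,t}$ for $s\le a\le t$. Both $\psi$ and $J^f[u]$ are additive.

**Lemma 1.** *Let $Z$ be additive on $[S,T]$, with $\|Z_{s,t}\|_p\le B(t-s)^{1/2}$.*

1. *For $0<r\le1$, $\operatorname{Lip}_p(P_rZ_{S,t})\lesssim B\log(2/r)$.*
2. *$\|Z_{S,t}(x)-Z_{S,t'}(y)\|_{L^p}\lesssim B(|t-t'|+|x-y|)^{1/4}$.*
3. *Let $p>32/\kappa$ and $\lambda\le1$. Suppose $\|Z_{S,t}(x)\|_{L^p}\le\lambda B$ on a possibly degenerate rectangle with sides at most $1$. Then the supremum of $|Z_{S,t}(x)|$ over that rectangle has $L^p$ norm $\lesssim\lambda^{1-\kappa/4}B$.*

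*Proof.* Put $t_j=\max(S,t-(2^j-1)r)$. Then $P_rZ_{S,t}=\sum_jP_{2^jr}Z_{t_{j+1},t_j}$. There are $O(\log(2/r))$ nonzero terms, and each has $\operatorname{Lip}_p\lesssim B$ by (2). This proves part 1.

For part 2 let $r=|x-y|^2$. If $r<t-S$, write $Z_{S,t}=P_rZ_{S,t-r}+Z_{t-r,t}$ and use part 1. This bounds the spatial increment by $CB|x-y|^{1/2}$, a bound that is trivial if $r\ge t-S$. For time increments use $Z_{S,t'}-Z_{S,t}=Z_{t,t'}+(P_{t'-t}-1)Z_{S,t}$.

For part 3, interpolation bounds the increments by $CB\lambda^{1-\kappa/4}(|t-t'|+|x-y|)^{\kappa/16}$. Apply Kolmogorov's criterion. ∎

Let $f$ be smooth. Write $f_\tau(\phi)(y)=(G_{\rho_\tau(y)}f)(\phi(y))$, and likewise $f'_\tau$ and $f_\tau''$. By (3), $|f^{(k)}_\tau|\lesssim\tau^{\kappa-1/2-k/4}$. The corrector and its derivative are
$$U_h(\phi)=\int_0^hP_{h-\tau}f_\tau(P_\tau\phi)\,d\tau,\qquad U_h'(\phi)\chi=\int_0^hP_{h-\tau}\big[f'_\tau(P_\tau\phi)P_\tau\chi\big]d\tau .$$
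Integrating in $\tau$ gives
$$\begin{gathered}|U_h(\phi)|\lesssim h^{1/2+\kappa},\qquad \|U_h'(\phi)\chi\|_p\lesssim h^{1/4+\kappa}\|\chi\|_p,\\ \|(U_h'(\phi)-U_h'(\tilde\phi))\chi\|_p\lesssim h^\kappa\|\phi-\tilde\phi\|_{2p}\|\chi\|_{2p}.\end{gathered} \tag{4}$$
For $\mathcal F_s$-measurable $\phi$ we have $U_h(\phi)=E_sI^f_{s,s+h}(\phi)$. Hence
$$U_{2h}(\phi)=P_hU_h(\phi)+E_sU_h(X_{s,s+h}\phi). \tag{5}$$

**Dyadic notation.** Given $[S,T]\subset[0,1]$, put $H=T-S$ and let $\Pi_n$ be its partition into $2^n$ equal intervals. In a sum over $[s,t]\in\Pi_n$, the letter $a$ denotes the midpoint and $h=2^{-n-1}H$. For adapted $u$ put
$$\mathcal M_n[u]=\sum_{\Pi_n}P_{T-t}(1-E_s)U_h(X_{s,a}u_s).$$

**Lemma 2.** *For adapted $u$ and $\tilde u$,*
$$\|\mathcal M_n[u]\|_p\lesssim2^{-n\kappa}H^{1/2+\kappa},\qquad \|\mathcal M_n[u]-\mathcal M_n[\tilde u]\|_p\lesssim2^{-n\kappa}H^{1/4+\kappa}\sup_{s\in[S,T]}\|u_s-\tilde u_s\|_p .$$

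*Proof.* Fix $(r,y)$. The process $m_q=P_{r-q}X_{s,q}u_s(y)$, for $s\le q\le r$, is a martingale with bracket $\rho_{r-s}(y)-\rho_{r-q}(y)$. Itô's formula gives $d f_{r-q}(m_q)=f'_{r-q}(m_q)\,dm_q$. By stochastic Fubini, the summand for $[s,t]$, evaluated at $x$, equals $\int_s^a\!\int_D k_u(q,z)W(dq,dz)$, where
$$k_u(q,z)=\int_a^t\!\!\int_D P_{T-r}(x,y)\,f'_{r-q}(P_{r-q}X_{s,q}u_s)(y)\,P_{r-q}(y,z)\,dy\,dr .$$
The semigroup property yields
$$|k_u(q,z)|\lesssim h^{1/4+\kappa}P_{T-q}(x,z),\qquad \|(k_u-k_{\tilde u})(q,z)\|_{L^p}\lesssim h^\kappa\|u_s-\tilde u_s\|_pP_{T-q}(x,z).$$
The intervals $[s,a]$ are disjoint, so $\mathcal M_n[u](x)$ is a single stochastic integral. Apply the Burkholder–Davis–Gundy and Minkowski inequalities, with $\int_S^T\!\int P_{T-q}(x,z)^2dz\,dq\lesssim H^{1/2}$. ∎

Suppose $\|\psi_{s,t}\|_p=O((t-s)^{1/2})$. Since $f$ is Lipschitz, $\|J^f_{s,t}[u]-U_{t-s}(u_s)\|_p=O((t-s)^{5/4})$, with a constant depending on $f$ and $u$. Therefore
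$$J^f_{S,T}[u]=\lim_n\sum_{\Pi_n}P_{T-t}U_{t-s}(u_s). \tag{6}$$
Telescoping with (5) gives
$$J^f_{S,T}[u]=U_H(u_S)+\sum_{n\ge0}\mathcal M_n[u]+\sum_{n\ge0}\sum_{\Pi_n}P_{T-t}\big(U_h(u_a)-U_h(X_{s,a}u_s)\big). \tag{7}$$
For $u=X_{S,\cdot}\phi$ the last sum vanishes, so
$$I^f_{S,T}(\phi)=U_H(\phi)+\sum_{n\ge0}\mathcal M_n[X_{S,\cdot}\phi]. \tag{8}$$
Everything here is linear in $f$. Thus (4) and Lemma 2 give
$$\|I^f_{S,T}(\phi)\|_p\lesssim|f|_\beta H^{1/2+\kappa},\qquad \|I^f_{S,T}(\phi)-I^f_{S,T}(\tilde\phi)\|_p\lesssim|f|_\beta H^{1/4+\kappa}\|\phi-\tilde\phi\|_p . \tag{9}$$
This defines $I^f$ for all $f\in\mathcal B^\beta$, with the same bounds.

## 3. The second corrector

Let $f$ be smooth and $b\in\mathcal B^\beta$. For $0<r<\tau\le1$ and $y,z\in D$, let $\Sigma$ be the covariance matrix of $(V_{0,\tau}(y),V_{0,r}(z))$. Let $\gamma_\Sigma$ be the centred Gaussian density with this covariance, and put
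$$\Psi=\partial_1\gamma_\Sigma*(f\otimes b).$$
For smooth $b$ this is $\Psi(m)=E[f'(m_1+V_{0,\tau}(y))\,b(m_2+V_{0,r}(z))]$. Define
$$Q_h(\phi)(x)=\int_0^h\!\!\int_0^\tau\!\!\iint P_{h-\tau}(x,y)P_{\tau-r}(y,z)\,\Psi\big(P_\tau\phi(y),P_r\phi(z)\big)\,dz\,dy\,dr\,d\tau .$$

We use one elementary bound. Suppose a covariance matrix satisfies $\Sigma'\gtrsim\operatorname{diag}(\nu_1^2,\nu_2^2)+v_1v_1^{\top}+v_2v_2^{\top}$, where $0<\nu_i\le1$ and $v_i\in\mathbb R^2$. Then
$$\big|(v_1\cdot\nabla)^j(v_2\cdot\nabla)^k\,\gamma_{\Sigma'}*(f\otimes b)\big|\lesssim_{j,k}|f|_\beta|b|_\beta\,\nu_1^\beta\nu_2^\beta \tag{10}$$
for all $f,b\in C^\beta$. To see this, factor the Gaussian as a convolution. The diagonal factor turns $f\otimes b$ into a function with the stated bound. Each rank-one factor absorbs the derivatives in its own direction.

Since $V_{r,\tau}$ is independent of $\mathcal F_r$, we have $\det\Sigma\ge\rho_{\tau-r}(y)\rho_r(z)$. We distinguish two regions.

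*Far region: $r\le\tau/2$.* Here $\det\Sigma\gtrsim\Sigma_{11}\Sigma_{22}$, so $\Sigma\gtrsim\operatorname{diag}(\tau^{1/2},r^{1/2})$. By (10),
$$|\Psi|+r^{1/4}|\nabla\Psi|\lesssim|f|_\beta|b|_\beta\,\tau^{\kappa-3/4}r^{\kappa-1/2}. \tag{11}$$

*Near region: $r>\tau/2$.* Put
$$\nu=(\tau-r)^{1/4},\quad\sigma=\tau^{1/4},\quad\Gamma=1+|y-z|/\nu^2,\quad\mathbf 1=(1,1)^\top,\quad\partial_+=\partial_1+\partial_2 .$$
By (3), $\det\Sigma\gtrsim\nu^2\sigma^2$ and $\operatorname{tr}\Sigma\lesssim\sigma^2$. Moreover
$$\mathbf 1^\top\Sigma^{-1}\mathbf 1=\frac{E|V_{0,\tau}(y)-V_{0,r}(z)|^2}{\det\Sigma}\lesssim\Gamma\sigma^{-2}.$$
Hence
$$\Sigma\gtrsim\nu^2\,\mathrm{Id}+\Gamma^{-1}\sigma^2\mathbf 1\mathbf 1^\top,\qquad|\Sigma_{11}-\Sigma_{22}|\lesssim\Gamma\nu^2 . \tag{12}$$

In both regions $|\Psi|\lesssim\|f'\|_\infty|b|_\beta\min(r,\tau-r)^{-1/2}$. So $Q_h$ is well defined, and
$$|Q_h(\phi)|\lesssim\|f'\|_\infty|b|_\beta h^{3/2}. \tag{13}$$

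For smooth $b$ and $\mathcal F_s$-measurable $\phi$,
$$Q_h(\phi)=E_s\int_s^{s+h}P_{s+h-r}\big[f'(X_{s,r}\phi)\,I^b_{s,r}(\phi)\big]dr .$$
Put $a=s+h$. For $r\ge a$ we have $I^b_{s,r}(\phi)=P_{r-a}I^b_{s,a}(\phi)+I^b_{a,r}(X_{s,a}\phi)$. It follows that
$$Q_{2h}(\phi)=P_hQ_h(\phi)+E_sY_{s,a}(\phi),\qquad Y_{s,a}(\phi):=U_h'(X_{s,a}\phi)I^b_{s,a}(\phi)+Q_h(X_{s,a}\phi). \tag{14}$$
By (9) and (13), this identity extends to all $b\in\mathcal B^\beta$.

Call $(f,b)$ *admissible* if $f$ is smooth and $f=G_\varepsilon b$ for some $\varepsilon\ge0$. In the near region, (10) gives only $|\Psi|\lesssim\nu^{2\beta-1}$, which is not integrable in $r$ when $\beta\le-3/2$. For admissible pairs we gain the missing power.

**Lemma 3 (cancellation).** *For an admissible pair, in the near region and for $k=0,1$,*
$$|\partial_+^k\Psi(m)|\lesssim\Gamma^3\nu^{2\beta}\sigma^{-k}\big(\sigma^{-1}+\nu^{-2}|m_1-m_2|\big),\qquad|\partial_1\Psi(m)|\lesssim\nu^{2\beta-2}.$$

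*Proof.* Let $\Sigma_0=\Sigma+\operatorname{diag}(\varepsilon,0)$, and let $\Sigma_1$ be $\Sigma_0$ with its diagonal entries exchanged. For $0\le\theta\le1/2$ put
$$\Sigma_\theta=(1-\theta)\Sigma_0+\theta\Sigma_1,\qquad F_\theta=\gamma_{\Sigma_\theta}*(b\otimes b).$$
Then $\Psi=\partial_1F_0$. Let $\ell^2=\nu^2+\varepsilon$. Since $\Sigma_\theta\ge\Sigma_0/2$, (10) and (12) give
$$|\partial_1^j\partial_+^kF_\theta|\lesssim\Gamma^{k/2}\nu^{2\beta}\ell^{-j}\sigma^{-k}\qquad(j,k\ge0). \tag{15}$$
The case $j=2$ proves the second assertion. It also reduces the first assertion to the diagonal $m_1=m_2$. If $\ell\ge\sigma$, the case $j=1$ finishes the proof.

Suppose $\ell<\sigma$. The function $\partial_+^kF_{1/2}$ is symmetric in its two arguments. Hence, on the diagonal,
$$|\partial_1\partial_+^kF_{1/2}|=\tfrac12|\partial_+^{k+1}F_{1/2}|\lesssim\Gamma\nu^{2\beta}\sigma^{-k-1}.$$
Let $c=\Sigma_{11}+\varepsilon-\Sigma_{22}$, so that $|c|\lesssim\Gamma\ell^2$. The heat equation gives
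$$\partial_\theta F_\theta=-\tfrac c2(\partial_1^2-\partial_2^2)F_\theta=-\tfrac c2\,\partial_+(2\partial_1-\partial_+)F_\theta .$$
By (15) and $\ell<\sigma$, we get $|\partial_\theta\partial_1\partial_+^kF_\theta|\lesssim\Gamma^3\nu^{2\beta}\sigma^{-k-1}$. Integrate over $\theta\in[0,1/2]$. ∎

The term $|m_1-m_2|$ calls for some spatial regularity. For $N\ge1$ and the given $p$, call $\phi$ *$(s,N)$-regular* if
$$\operatorname{Lip}_p\big(P_r(\phi-V_{0,s})\big)\le Nr^{-\kappa}(s+r)^{-1/2},\qquad0<r\le1-s .$$
Three facts follow from (2) and Lemma 1(1).

- The function $u_0$ is $(0,C(1+\|u_0\|_\infty))$-regular.
- If $\phi$ is $(s,N)$-regular, then $X_{s,t}\phi$ is $(t,N)$-regular.
- If $u_S$ is $(S,N)$-regular and $\|\psi_{s,t}\|_p\le B(t-s)^{1/2}$ on $[S,T]$, then $u_t$ is $(t,N+CB)$-regular for $t\in[S,T]$.

Put $\omega_{s,t}=(t-s)^{1+\kappa}t^{-1/2}$. Then
$$\omega_{S,T}\le H^{1/2+\kappa},\qquad\sum_{\Pi_n}\omega_{s,t}\le2\cdot2^{-n\kappa}\omega_{S,T}.$$

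**Lemma 4.** *Let $(f,b)$ be admissible, let $\phi$ be $(s,N)$-regular, and let $s+h\le1$. Then:*

1. *$\|Q_h(\phi)\|_p\lesssim h^{3/4+\kappa}+N\omega_{s,s+h}$.*
2. *For all fields $\chi_1,\chi_2$,*
$$\|Q_h(\phi+\chi_1+\chi_2)-Q_h(\phi)\|_p\lesssim h^{1/2+\kappa}\|\chi_1\|_{2p}+h^{1/4+\kappa}\|\chi_2\|_p+N\omega_{s,s+h}.$$
3. *Let $\tilde Q$ correspond to another admissible pair, with $|f-\tilde f|_\beta+|b-\tilde b|_\beta\le\delta$. Then $\|Q_h(\phi)-\tilde Q_h(\phi)\|_p\lesssim N\delta^{2\kappa}$.*

*Proof.* By (11), the far region contributes $O(h^{3/4+2\kappa})$, $O(h^{1/2+2\kappa}\|\chi_1+\chi_2\|_p)$ and $O(\delta)$ to the three quantities.

In the near region, $\nu^{2\beta}=(\tau-r)^{2\kappa-1}$, and its integral over $r$ is $O(\tau^{2\kappa})$. By (2), every power of $\Gamma$ has a bounded integral against $P_{\tau-r}(y,z)\,dz$. For any field $\chi$, writing $P_\tau=P_{\tau-r}P_r$ gives
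$$\nu^{-2}\|P_\tau\chi(y)-P_r\chi(z)\|_{L^p}\lesssim\Gamma\operatorname{Lip}_p(P_r\chi). \tag{16}$$
Let $m=(P_\tau\phi(y),P_r\phi(z))$. Apply (16) to $V_{0,s}$ and to $\phi-V_{0,s}$. This gives $\sigma^{-1}+\nu^{-2}|m_1-m_2|\le\Theta_1+\Theta_2$, with
$$\|\Theta_1\|_{L^{2p}}\lesssim\Gamma\sigma^{-1},\qquad\|\Theta_2\|_{L^p}\lesssim\Gamma N\tau^{-\kappa}(s+\tau)^{-1/2}.$$
Part 1 follows from Lemma 3 and the bound $\int_0^h\tau^\kappa(s+\tau)^{-1/2}d\tau\le2\omega_{s,s+h}$.

For part 2 put $\chi=\chi_1+\chi_2$ and $\mu=(P_\tau\chi(y),P_r\chi(z))$. Move from $m$ to $m+\mu_2\mathbf 1$, which leaves $m_1-m_2$ unchanged, and then to $m+\mu$. Lemma 3 gives
$$|\Psi(m+\mu)-\Psi(m)|\lesssim\Gamma^3\nu^{2\beta}\Big[\Theta_1\min(1,\sigma^{-1}|\mu_2|)+\Theta_2+\nu^{-2}|\mu_1-\mu_2|\Big].$$
Using $\min(1,x)\le\sqrt x$ and Young's inequality for the $\chi_2$ part,
$$\Theta_1\min(1,\sigma^{-1}|\mu_2|)\le\sigma^{-1}\Theta_1|P_r\chi_1(z)|+\sigma^2\Theta_1^2+\sigma^{-3}|P_r\chi_2(z)| .$$
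By (16) and (2), the square bracket therefore has $L^p$ norm at most
$$C\Gamma^2\big(\tau^{-1/2}\|\chi_1\|_{2p}+\tau^{-3/4}\|\chi_2\|_p+N\tau^{-\kappa}(s+\tau)^{-1/2}\big).$$
Integration proves part 2.

For part 3 we may assume $\delta\le1$. By bilinearity and (10), $|\Psi-\tilde\Psi|\lesssim\delta\nu^{2\beta-1}$. So the set $\nu\ge\delta^{1/2}$ contributes $O(\delta^{1/2})$. On the remaining set, $\tau-r<\delta^2$. There we bound $\Psi$ and $\tilde\Psi$ separately as in part 1, which gives $O(N\delta^{4\kappa})$. ∎

## 4. Expansion of the drift

Call an adapted process $u$ on $[S,T]$ *$(b,K,N)$-controlled* if $u_S$ is $(S,N)$-regular and
$$\|e_{s,t}\|_p\le K(t-s)^{3/4}t^{-1/4}\qquad(S\le s<t\le T).$$
Put $\Lambda=K+N$. By (9), $\|\psi_{s,t}\|_p\lesssim(1+K)(t-s)^{1/2}$. Hence every $u_s$ is $(s,C\Lambda)$-regular. Define
$$J_n=\sum_{\Pi_n}P_{T-t}(U_{t-s}+Q_{t-s})(u_s),\qquad\mathcal N_n[u]=\sum_{\Pi_n}P_{T-t}(1-E_s)Y_{s,a}(u_s).$$

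**Proposition 5.** *Let $(f,b)$ be admissible and let $u$ be $(b,K,N)$-controlled. Then $J_n\to J:=J^f_{S,T}[u]$, and*
$$J_{n+1}-J_n=\mathcal M_n[u]+\mathcal N_n[u]+\mathcal R_n,$$
*where*
$$\|\mathcal N_n[u]\|_p\lesssim2^{-n\kappa}(H^{3/4+\kappa}+\Lambda\omega_{S,T}),\qquad\|\mathcal R_n\|_p\lesssim2^{-n\kappa}\Lambda\omega_{S,T}.$$
*Consequently*
$$\|J\|_p+2^{n\kappa}\|J-J_n\|_p\lesssim H^{1/2+\kappa}+\Lambda\omega_{S,T}. \tag{17}$$

*Proof.* Convergence follows from (6) and (13). For $[s,t]\in\Pi_n$ abbreviate $X=X_{s,a}u_s$, $I=I^b_{s,a}(u_s)$ and $e=e_{s,a}$, so that $u_a=X+I+e$. By (5) and (14), the decomposition holds with $\mathcal R_n=\sum_{\Pi_n}P_{T-t}R_{s,t}$, where
$$\begin{aligned}R_{s,t}={}&[U_h(X+I+e)-U_h(X+I)]+[U_h(X+I)-U_h(X)-U_h'(X)I]\\&+[Q_h(X+I+e)-Q_h(X)].\end{aligned}$$
Use (4), and Lemma 4(2) with $\chi_1=I$ and $\chi_2=e$. Since $a\ge t/2$, (9) gives
$$\|R_{s,t}\|_p\lesssim h^{1/4+\kappa}\|e\|_p+h^\kappa\|I\|_{2p}^2+h^{1/2+\kappa}\|I\|_{2p}+\Lambda\omega_{s,t}\lesssim\Lambda\omega_{s,t}.$$
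Summing proves the bound on $\mathcal R_n$.

At each $x$, the summands of $\mathcal N_n$ are martingale differences. By (4), (9) and Lemma 4(1), their $L^p$ norms are $\lesssim h^{3/4+\kappa}+\Lambda\omega_{s,t}$. Burkholder's inequality bounds $\|\mathcal N_n\|_p$ by a constant times the $\ell^2$ sum of these norms, which gives the claim. Finally, (17) follows by adding the bounds of Lemma 2, (4) and Lemma 4(1). ∎

Apply (17) to a solution $u$, with $f=G_\varepsilon b$. All moments are bounded uniformly in $\varepsilon$. So the convergence in (a) holds in $L^p$ at each point, and by additivity it holds for every $\psi_{s,t}$. In particular,
$$\|\psi_{s,t}\|_p\le C(t-s)^{1/2+\kappa}, \tag{18}$$
where $C$ also depends on $K_p$ and $\|u_0\|_\infty$.

**Proposition 6 (a priori bounds).** *Let $g$ be smooth and $A\ge1$. Let $\zeta$ be deterministic, with $|\zeta_t(x)|\le At^{-1/2}$. Let $v$ solve the equation with drift $g(v)+\zeta$ on $[S_0,1]$, from an $\mathcal F_{S_0}$-measurable, $(S_0,A)$-regular initial value. Then $v$ is $(g,CA,A)$-controlled, and*
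$$\|J^g_{s,t}[v]\|_p\lesssim A^{1-\kappa}(t-s)^{1/2+\kappa}. \tag{19}$$

*Proof.* Fix $\ell\in(0,1]$. Let $K$ be the supremum of $t^{1/4}(t-s)^{-3/4}\|e_{s,t}\|_p$ over $t-s\le\ell$, where $e$ is formed from $v$ and $g$. It is finite, because
$$|e_{s,t}|\le2\|g\|_\infty(t-s)+2A(t-s)t^{-1/2}.$$

Cut an arbitrary $[s,t]$ into $m=\lceil(t-s)/\ell\rceil$ equal pieces. The $i$-th right endpoint is at least $i(t-s)/m$. So additivity and (9) give
$$\|\psi_{s,t}\|_p\lesssim(m^{1/2}+Km^{1/4})(t-s)^{1/2}.$$
Thus, on any $[S,T]$ with $H\le\ell$, the process $v$ is $(g,K,N)$-controlled with
$$N\lesssim A+\ell^{-1/2}+K(1+T/\ell)^{1/4}.$$

Apply Proposition 5 to the pair $(g,g)$ and subtract (8):
$$e_{S,T}=Q_H(v_S)+\sum_n\big(\mathcal M_n[v]-\mathcal M_n[X_{S,\cdot}v_S]+\mathcal N_n[v]+\mathcal R_n\big)+\int_S^TP_{T-r}\zeta_r\,dr .$$
Since $\|v_s-X_{S,s}v_S\|_p\lesssim(1+K)H^{1/2}$, Lemma 2 yields
$$\|e_{S,T}\|_p\lesssim(1+K)H^{3/4+\kappa}+(K+N)\omega_{S,T}+AHT^{-1/2}.$$
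Multiply by $T^{1/4}H^{-3/4}$ and use $(1+T/\ell)H/T\le2$. We obtain
$$K\le C(A+\ell^{-1/2})+C\ell^\kappa K .$$
Fix $\ell$ with $C\ell^\kappa\le1/2$. Then $K\lesssim A$. On intervals longer than $\ell$, the bound on $\psi$ and (9) give $\|e_{s,t}\|_p\lesssim A$. This proves the first assertion.

For (19), cut $[s,t]$ into $m=\lceil A\rceil$ equal pieces and sum (17). The result is $\lesssim(m^{1/2}+Am^{-\kappa})(t-s)^{1/2+\kappa}$. ∎

In the next two propositions $u$ is a solution with drift $b$. Constants may also depend on $\|u_0\|_\infty$ and $K_{2p}$.

**Proposition 7 (one-step error).** *Let $g$ be smooth with $|g-b|_\beta\le\delta$, where $0<\delta\le1$. Let $|\eta|\le1$ and $0<S<T\le1$. Let $w$ solve the equation with drift $g+\eta$ on $[S,T]$, with $w_S=u_S$. Then*
$$\|w_T-u_T-\eta H\|_p\lesssim H^{1+\kappa}S^{-1/2}+\delta^{\kappa^2}.$$

*Proof.* By Proposition 6, $w$ is $(g,C,C)$-controlled for the exponent $2p$. Since $w_S=u_S$, (9) gives
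$$\Delta:=\sup_{s\in[S,T]}\|w_s-u_s\|_{2p}\lesssim\delta+H^{3/4}S^{-1/4}.$$
At each point, in $L^p$,
$$w_T-u_T-\eta H=J^g_{S,T}[w]-\lim_{\varepsilon\to0}J^{G_\varepsilon b}_{S,T}[u].$$
Take $\varepsilon$ so small that $|G_\varepsilon b-b|_\beta\le\delta$. Expand both terms by Proposition 5 up to a level $n_0$, using the pairs $(g,g)$ and $(G_\varepsilon b,b)$ respectively. The tails contribute $O(2^{-n_0\kappa})$. All the terms $\mathcal R_n$ together contribute $O(\omega_{S,T})$.

In the remaining terms for $u$, namely $J_0$ and $\mathcal M_n,\mathcal N_n$ for $n<n_0$, replace the pair $(G_\varepsilon b,b)$ by $(g,g)$. By linearity, (4), (9) and Lemma 4(3), this costs $O(2^{n_0}\delta^{2\kappa})$. The two terms $J_0$ now agree.

By (4), (9) and Lemma 4(2) with $\chi_2=0$,
$$\|Y_{s,a}(w_s)-Y_{s,a}(u_s)\|_p\lesssim h^{1/2+\kappa}\Delta+\omega_{s,t}.$$
Lemma 2 and Burkholder's inequality therefore give
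$$\|\mathcal M_n[w]-\mathcal M_n[u]\|_p+\|\mathcal N_n[w]-\mathcal N_n[u]\|_p\lesssim2^{-n\kappa}\big(H^{1/4+\kappa}\Delta+\omega_{S,T}\big).$$
Sum over $n$ and choose $2^{n_0}\asymp\delta^{-\kappa}$. ∎

## 5. From one step to stability

We use the classical comparison principle. Take two solutions with the same smooth drift, the same noise and ordered forcing terms. Their difference solves a linear heat equation with a bounded potential and a source of one sign. So an initial ordering persists. The same holds on a bounded space-time rectangle, provided the forcing terms are ordered there and the solutions are ordered on its parabolic boundary.

**Proposition 8.** *Fix $p>32/\kappa$, $t_*\in(0,1]$ and $\varepsilon>0$. There is $\delta>0$, depending on $u$ only through $M_0$, $\|u_0\|_\infty$ and $K_{2p}$, with the following property. Let $g$ be smooth with $|g-b|_\beta\le\delta$, and let $\|v_0-u_0\|_\infty\le\delta$. Then the solution $v$ with data $(g,v_0)$ satisfies*
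$$\sup_xE\big|\arctan u_{t_*}(x)-\arctan v_{t_*}(x)\big|\le10\pi\varepsilon .$$

*Proof.* First let $D=\mathbb R$. All bounds are uniform under translation, so we take $x=0$. We choose parameters in the order $A,L,\eta,t_0,H,\delta$, with $A\ge1\ge\eta>0$.

Let $\vartheta(t)=t^{(\kappa-1)/2}$. It is square integrable on $(0,1]$, and $1\le\vartheta(t)\le t^{-1/2}$. For $j=1,\dots,L$ put
$$D_j=[-3j,3j],\qquad\zeta^j_t(x)=\vartheta(t)\big(\eta\,1_{\{|x|\le3L+1\}}+A\,1_{\{||x|-3j|\le1\}}\big).$$
The first term is a small push. The second is a barrier at the ends of $D_j$. Let $v^j$ solve the equation with drift $g+\zeta^j$ and initial value $v_0$. Then $v^j\ge v$, and
$$v^j_t-u_t=P_t(v_0-u_0)+\int_0^tP_{t-r}\zeta^j_r\,dr+Z_{0,t},\qquad Z_{s,t}=J^g_{s,t}[v^j]-\psi_{s,t}.$$
For an absolute constant $c>0$, the integral is at least $c\eta t^{1/2+\kappa/2}$ on $D_j$, and at least $cAt^{1/2+\kappa/2}$ at $\pm3j$.

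By (18) and (19), $\|Z_{s,t}\|_p\lesssim A^{1-\kappa}(t-s)^{1/2+\kappa}$. Apply Lemma 1(3) on the time intervals $[0,2^{-i}]$ and sum over $i$. Since $(\frac12+\kappa)(1-\frac\kappa4)>\frac12+\frac{3\kappa}4$, every unit interval $\mathcal I$ satisfies
$$E\sup_{0<t\le1,\ x\in\mathcal I}t^{-1/2-3\kappa/4}|Z_{0,t}(x)|\lesssim A^{1-\kappa}. \tag{20}$$
The constant does not depend on $j,L,\eta$ or $g$.

*Step 1: the barrier.* By (20), we can choose $A$ so that for each $j$, with probability at least $1-\varepsilon$,
$$|Z_{0,t}(\pm3j)|\le\tfrac c2At^{1/2+\kappa/2}\quad\text{for all }t\le1 .$$

*Step 2: the cost in law.* Let $\mathcal E_j=\exp(W(\zeta^j)-\frac12\|\zeta^j\|_{L^2}^2)$. Then $E[\mathcal E_i\mathcal E_j]=\exp\langle\zeta^i,\zeta^j\rangle_{L^2}$. The barriers have disjoint supports, so
$$\lim_{\eta\to0}E\Big|\frac1L\sum_{j=1}^L\mathcal E_j-1\Big|^2=\frac{e^{4A^2/\kappa}-1}{L}.$$
Choose $L$, and then $\eta$, so that $E|L^{-1}\sum_j\mathcal E_j-1|\le\varepsilon$.

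*Step 3: the initial layer.* By (20), we can choose $t_0\in(0,t_*)$ so that for each $j$, with probability at least $1-\varepsilon$,
$$|Z_{0,t_0}|\le\tfrac c2\eta t_0^{1/2+\kappa/2}\quad\text{on }D_L .$$
Put $\lambda=\frac c4\eta t_0^{1/2+\kappa/2}$ and require $\delta\le\lambda$. Then, with probability at least $1-2\varepsilon$,
$$v^j\ge u+\lambda\quad\text{on the parabolic boundary of }[t_0,t_*]\times D_j . \tag{21}$$

*Step 4: the time steps.* Divide $[t_0,t_*]$ into equal steps $[t_k,t_{k+1}]$ of length $H$, and require $\delta^{\kappa^2}\le H^2$. On each step, let $w^k$ solve the equation with drift $g+\eta$, starting from $u_{t_k}$.

Apply Lemma 1(3) to the additive family $J^g_{s,t}[w^k]-\psi_{s,t}$, using Proposition 7, (18) and (19). For small $H$ and every unit interval $\mathcal I$,
$$\Big\|\sup_{\mathcal I}|w^k_{t_{k+1}}-u_{t_{k+1}}-\eta H|\Big\|_{L^p}\le C(t_0)H^{1+\kappa/2},\qquad\Big\|\sup_{[t_k,t_{k+1}]\times\mathcal I}|w^k-u|\Big\|_{L^p}\lesssim H^{1/4}.$$
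Consider the event that, for every $k$,
$$w^k_{t_{k+1}}\ge u_{t_{k+1}}\ \text{ on }D_L,\qquad w^k\le u+\lambda\ \text{ on }[t_k,t_{k+1}]\times D_L . \tag{22}$$
By Markov's inequality and a union bound, it fails with probability at most
$$C(t_0)LH^{-1}\big[(H^{\kappa/2}/\eta)^p+(H^{1/4}/\lambda)^p\big].$$
Choose $H$ so that this is at most $\varepsilon$. Then fix $\delta$.

*Step 5: comparison.* Assume (21) and (22). We claim that $u_{t_k}\le v^j_{t_k}$ on $D_j$ for every $k$. For $k=0$ this is part of (21).

Suppose it holds for $k$. Then $w^k\le v^j$ at time $t_k$ on $D_j$. On the lateral boundary, $w^k\le u+\lambda\le v^j$. Also $\zeta^j\ge\eta$ on $D_j$. The comparison principle and (22) now give
$$u_{t_{k+1}}\le w^k_{t_{k+1}}\le v^j_{t_{k+1}}\quad\text{on }D_j .$$
This proves the claim. Hence $\mathbb P(u_{t_*}(0)>v^j_{t_*}(0))\le3\varepsilon$ for each $j$.

*Step 6: removing the push.* Write $F(u)=\arctan u_{t_*}(0)$. Since $v^j\ge v$, Step 5 and the Cameron–Martin theorem give
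$$E(F(u)-F(v))^+\le E[F(v^j)-F(v)]+3\pi\varepsilon=E[(\mathcal E_j-1)F(v)]+3\pi\varepsilon .$$
Average over $j$ and use Step 2. The left side is then at most $4\pi\varepsilon$. The same argument with $-\zeta^j$ and $-\eta$ bounds $E(F(v)-F(u))^+$.

If $D$ is compact, take $A=L=1$, $D_1=D$ and $\zeta^1=\eta\vartheta$. There is no lateral boundary, so Step 1 is omitted. In Step 2, $\mathcal E_1\to1$ in $L^2$ as $\eta\to0$. The other steps are unchanged. ∎

## 6. Proofs of Theorem A and Corollary B

All moments of $u$ and $v$ are uniformly bounded, by (18) and (19). So Proposition 8 implies $\|u_t-v_t\|_p\to0$ as $\delta\to0$, for each $t$ and $p$. Lemma 1(2) makes this convergence uniform in $t$. Lemma 1(3) then gives locally uniform convergence in probability.

**Uniqueness.** Take smooth $b_n\to b$ in $\mathcal B^\beta$, with classical solutions $u^n$. Every solution $u$ is the limit of the $u^n$. The $u^n$ depend only on $W$ and $u_0$, so any two solutions agree.

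**Existence.** By Proposition 6, the $u^n$ satisfy (b), with their own drifts, with constants independent of $n$. Proposition 8, applied to pairs $u^n,u^m$, shows that they are Cauchy in the senses just described. Their limit $u$ is adapted to the filtration of $W$, and its drift part is continuous. By (9), condition (b) passes to the limit.

To check (a), apply (17) to $u^n$ on $[0,t]$ with the two admissible pairs $(G_\varepsilon b_n,b_n)$ and $(b_n,b_n)$. Compare the level-$k$ sums using (4) and Lemma 4(3). This gives
$$\big\|J^{G_\varepsilon b_n}_{0,t}[u^n]-\psi^n_{0,t}\big\|_p\le C\big(2^{-k\kappa}+2^k|G_\varepsilon b_n-b_n|_\beta^{2\kappa}\big).$$
Let $n\to\infty$, then $\varepsilon\to0$, then $k\to\infty$. This proves (a).

**Stability.** For smooth $b_n$ this was shown above. For general $b_n$, choose smooth $g_n$ with $|g_n-b_n|_\beta\le1/n$ whose solution from $u_0^n$ is within $1/n$ of $u^n$ in $\sup_t\|\cdot\|_p$. Then apply the smooth case to $g_n$. ∎

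**Proof of Corollary B.** Choose $\beta\in(-3/2,\min(\alpha,-1))$, so that $\kappa>1/8$. Suppose $\|\psi_{s,t}\|_p\le C_p(t-s)^{5/8}$ for all $p$. By (4), each summand in the last sum of (7) has norm $O(|f|_\beta h^{7/8+\kappa})$, and $7/8+\kappa>1$. Subtracting (8) and using Lemma 2, we get
$$\|J^f_{S,T}[u]-I^f_{S,T}(u_S)\|_p\le C|f|_\beta H^{7/8+\kappa}\qquad\text{for every smooth }f. \tag{23}$$

Let $u$ be a solution in the sense of [2, 6], in the class $\mathcal V(5/8)$. It satisfies (a). Taking $f=G_\varepsilon b$ in (23) and letting $\varepsilon\to0$ gives (b). So $u$ is the solution of Theorem A.

Conversely, the solution of Theorem A lies in $\mathcal V(5/8)$ by (18). By (23) and (9), $\|J^f_{s,t}[u]\|_p\le C|f|_\beta(t-s)^{1/2}$. Lemma 1(3) now shows that $J^{b_n}_{0,\cdot}[u]$ converges locally uniformly in probability along every smooth sequence $b_n\to b$ in $C^\beta$. The limit does not depend on the sequence, and it equals $\psi_{0,\cdot}$ by (a). ∎

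## 7. Proof of Theorem C

Put
$$q_n(z)=\sqrt{2/n}\,\cos z\sum_{j=n+1}^{2n}\sin(2^jz),\qquad b_n=-\tfrac14q_n'' .$$
Then
$$\varepsilon\|G_\varepsilon b_n\|_\infty\lesssim n^{-1/2}\sum_j\varepsilon4^je^{-c\varepsilon4^j}\lesssim n^{-1/2},$$
so $|b_n|_{-2}\to0$. The Fourier coefficients show three further facts.

- The $q_n$ are bounded in $L^2(0,2\pi)$ and tend weakly to $0$.
- Their mean-zero primitives tend to $0$ uniformly.
- $q_n^2\to\cos^2$ weakly as measures on $\mathbb R/2\pi\mathbb Z$.

Identify elements of $C(\mathbb T)$ that differ by a constant in $2\pi\mathbb Z$. Let $\mu$ be the law of a Brownian bridge plus an independent constant, uniform on $[0,2\pi)$. It is invariant under rotations of $\mathbb T$. The driftless solution converges in law to $\mu$ from every starting point, as its Fourier modes show.

With drift $b_n$, equation (1) is a gradient system. It has the invariant finite measure $Z_{n,1}\,\mu$, where
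$$Z_{n,t}(\phi)=\exp\Big(-\frac12\int_0^tq_n'(\phi(x))\,dx\Big).$$
This is the classical Gibbs formula (compare [8]). It follows from the finite-dimensional formula by Fourier–Galerkin approximation.

**Claim.** *$Z_{n,1}\to Z:=\exp(\frac12\int_0^1\cos^2\phi(x)\,dx)$ weakly in $L^2(\mu)$.*

First let $\phi$ be a Brownian motion from any starting point. The $L^2$ bound on $q_n$ gives $E\int_0^tq_n^2(\phi)\,dx\lesssim\sqrt t$, uniformly in $n$ and in the starting point. By Khasminskii's lemma, all exponential moments of $\int_0^1q_n^2(\phi)\,dx$ are bounded in $n$.

Write $\mathcal E_t(k)=\exp(\int_0^tk\,d\phi-\frac12\int_0^tk^2dx)$. Itô's formula for the primitive of $q_n$ gives
$$Z_{n,t}=\exp\Big(\int_0^tq_n(\phi)\,d\phi+o(1)\Big)=\mathcal E_t(q_n(\phi))\exp\Big(\frac12\int_0^tq_n^2(\phi)\,dx+o(1)\Big),$$
with a uniform $o(1)$. Hence $Z_{n,t}$ is bounded in every $L^p$, and
$$\lim_{t\to0}\limsup_n\|Z_{n,t}-1\|_{L^4}=0. \tag{24}$$

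Brownian local time is continuous and compactly supported in space. So, almost surely,
$$\int_0^tq_n^2(\phi)\,dx\to\int_0^t\cos^2\phi\,dx,\qquad\int_0^tq_n(\phi)k\,dx\to0$$
for each deterministic step function $k$. By the moment bounds,
$$E\big[\mathcal E_t(q_n(\phi))\,\mathcal E_t(k)\big]=E\Big[\mathcal E_t(q_n(\phi)+k)\,e^{\int_0^tq_n(\phi)k\,dx}\Big]\to1 .$$
The variables $\mathcal E_t(k)$ span a dense subspace of $L^2$, so $\mathcal E_t(q_n(\phi))\to1$ weakly. Therefore $Z_{n,t}\to\exp(\frac12\int_0^t\cos^2\phi\,dx)$ weakly in $L^2$.

For $t<1$, the law of $\phi|_{[0,t]}$ under $\mu$ has a bounded density with respect to Brownian motion with a uniform starting point. So these conclusions also hold under $\mu$ for $t<1$. Rotation invariance and Hölder's inequality give
$$\|Z_{n,1}-Z_{n,t}\|_{L^2(\mu)}\le\|Z_{n,t/2}\|_{L^8(\mu)}^2\,\|Z_{n,1-t}-1\|_{L^4(\mu)} .$$
Letting $t\to1$ and using (24) proves the claim.

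Now let $\mathcal P^n$ and $\mathcal P$ be the time-one transition operators for the drifts $b_n$ and $0$. Suppose that convergence in law held for every $u_0\in C(\mathbb T)$. For bounded continuous $F$ on the quotient space, we would have $\mathcal P^nF\to\mathcal PF$ pointwise, and hence in $L^2(\mu)$. By the claim we could pass to the limit in
$$\int\mathcal P^nF\;Z_{n,1}\,d\mu=\int F\,Z_{n,1}\,d\mu .$$
So $Z\mu$ would be invariant for $\mathcal P$. The driftless dynamics converges to $\mu$, so $Z$ would be constant $\mu$-almost everywhere. It is not, and this contradiction proves Theorem C. ∎
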